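\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}
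\DeclareMathOperator{\depth}{depth}
\newcommand{\head}[1]{\vspace{0.5cm}\noindent{\textbf{\sffamily #1}}}
\newcommand{\step}[1]{\medskip\noindent\textsl{Step} #1.}

\title[Calabi--Yau Threefolds with Few Minimal Models]{Boundedness of Calabi--Yau Threefolds\\ with Few Minimal Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Calabi--Yau threefolds with Picard number at least two, non-zero Euler number and a bounded number of marked minimal models are bounded in codimension one. No polarization, fibration or topological type is fixed. In particular, apart from finitely many deformation families, every Calabi--Yau threefold with Picard number at least two and non-zero Euler number admits a flop. For Calabi--Yau fibrations whose fibers satisfy our hypotheses, we remove the polarization from the boundedness theorem of Jiang, Jiao and Zhu.
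\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\bC$. A \textit{Calabi--Yau threefold} is a smooth, projective, simply connected threefold $X$ with $K_X\sim 0$. Its Picard number is $\rho(X)$ and its Euler number is $e(X)=c_3(X)$.
\vspace*{10pt}

Yau asked whether Calabi--Yau threefolds have only finitely many topological types. Algebraically, one expects them to form a bounded family. Birkar \cite{Bir23} showed that a big divisor of bounded volume is enough for boundedness up to birational equivalence. Jiang, Jiao and Zhu \cite{JJZ} proved the relative counterpart: a Calabi--Yau fibration over a bounded base is bounded in codimension one if its canonical class is controlled and it carries a relative polarization of bounded volume on the fibers. See \cite{Zhu26} for a continuation. In these theorems the polarization is part of the hypothesis, and the central difficulty is to produce one.

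This has been done when $X$ has a fibration, by Gross \cite{Gro94}, Filipazzi--Hacon--Svaldi \cite{FHS25} and Engel--Filipazzi--Greer--Mauri--Svaldi \cite{EFGMS}. A second line of work, begun by Wilson \cite{Wil21} and continued in \cite{CYI,CYII}, fixes the cubic form and the second Chern class. Recently Xu \cite{Xu26} bounded the Hodge numbers of all Calabi--Yau threefolds; this does not bound the cubic form. Here we construct a polarization of bounded volume without a fibration and without fixing the topology.

\begin{thm}\label{thm:main}
Let $N\in\bN$. Consider Calabi--Yau threefolds $X$ such that
\begin{enumerate}
\item $\rho(X)\geq 2$,
\item $e(X)\neq 0$, and
\item $X$ has at most $N$ marked minimal models.
\end{enumerate}
Then the set of such $X$ is bounded in codimension one. If $N=1$, it is bounded.
\end{thm}

The two-dimensional analogue is false. A projective K3 surface of Picard number two has one minimal model and Euler number $24$, yet these surfaces are unbounded. Our proof uses the fact that on a threefold the second Chern class is a \emph{linear} form on divisors.

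\head{Depth of a Calabi--Yau threefold.}
Condition (3) can be weakened. The nef cones of the marked minimal models of $X$ all lie in $N^1(X)_{\bR}$, and what matters is how far each of them is from the boundary of the movable cone.

\begin{definition}
Let $X$ be a Calabi--Yau threefold.
\begin{enumerate}
\item Two marked minimal models of $X$ are \textit{adjacent} if their nef cones share a non-zero class.
\item A marked minimal model $Y$ is \textit{peripheral} if it has a nef $\bR$-class $B\neq 0$ such that $B^3=0$, or such that $B^2\cdot E=0$ for some prime divisor $E$.
\item The \textit{depth} of $X$ is the least integer $N\geq0$ such that every marked minimal model $Y_0$ begins a chain $Y_0,\dots,Y_n$ of successively adjacent models with $n\leq N$ and $Y_n$ peripheral. It is $\infty$ if there is no such $N$.
\end{enumerate}
\end{definition}

For instance, a model with a fibration or a divisorial contraction is peripheral. Under the hypotheses of Theorem \ref{thm:main} the depth is less than $N$; see Lemma \ref{lem:depth}.

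\begin{thm}\label{thm:depth}
Let $X$ be a Calabi--Yau threefold with $\rho(X)\geq2$, $e(X)\neq0$ and $\depth(X)\leq N$. Then $X$ carries a big divisor $H$ with
\[
\vol(H)\leq \rho(X)^3\cdot 10^{45N+63}.
\]
Moreover, some minimal model of $X$ lies in a bounded family depending only on $N$.
\end{thm}

We have not optimized the constants. The bound on $\rho(X)$ from \cite{Xu26} is needed only to make our bounded families independent of the Picard number.

\head{Flops and Calabi--Yau fibrations.}
The case $N=1$ of Theorem \ref{thm:main} is an existence theorem for flops.

\begin{cor}\label{cor:flop}
Outside finitely many deformation families, every Calabi--Yau threefold $X$ with $\rho(X)\geq2$ and $e(X)\neq0$ admits a flop, and in particular contains a rational curve.
\end{cor}

The divisor in Theorem \ref{thm:depth} can be chosen invariant under a finite group, at a bounded cost in volume. This lets us drop the relative polarization from \cite[Theorem 1.1]{JJZ} for the fibers treated here.

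\begin{cor}\label{cor:fib}
Let $d,N\in\bN$ and $r,\epsilon\in\bQ^{>0}$. Consider normal projective varieties $X$ such that
\begin{enumerate}
\item $X$ is $\epsilon$-lc and $\dim X=d$,
\item there is a contraction $f\colon X\to Z$ with $K_X\sim_{\bQ,Z}0$,
\item the very general fiber $F$ is a Calabi--Yau threefold with $\rho(F)\geq2$, $e(F)\neq0$ and $\depth(F)\leq N$, and
\item there is a very ample divisor $H_Z$ on $Z$ with $H_Z^{\dim Z}\leq r$ such that $f^*H_Z-K_X$ is pseudo-effective.
\end{enumerate}
Then the set of such $X$ is bounded in codimension one.
\end{cor}

These results do not settle Yau's question. They leave open the case $\rho=1$, the case $e=0$, and threefolds whose depth is infinite or tends to infinity. Infinite depth does occur, for example for the threefolds of Picard number two with infinite birational automorphism group in \cite{Ogu14}.

\head{Sketch of proof.}
For a nef class $L$ with $L^3=1$, let $m(L)$ be the infimum of the degrees $M\cdot L^2$ of non-zero pseudo-effective integral classes $M$. A convexity argument shows that if every big divisor has large volume, then $m(L)$ is large for some $L$ on some minimal model. It is therefore enough to bound $m$.

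Suppose that $m(L)$ is large. Counting sections along the diagonal of $X\times X$ gives a symmetric differential whose twist by $L$ is bounded relative to its order. If its locus of high multiplicity projected onto a set of dimension at least two, we would obtain an integral class $M$ of bounded degree. So this locus lies over finitely many curves and points. It follows that a bounded twist of $\Omega_X$ is nef on every other curve. With Riemann--Roch and $e(X)\neq0$ we then get
\[
\tfrac1{50}\leq c_2(X)\cdot L\leq 600.
\]
Thus, where $m$ is large, the cube root of the volume is comparable with a linear function on each nef cone. This forces the nef cone to be small, and $m$ drops by at most a constant factor across it. Hence many nef cones separate $L$ from a peripheral model.

Applying Riemann--Roch to symmetric differentials when $c_3\neq0$ is an idea of Wilson \cite{Wil94}, developed for the semi-ampleness problem in \cite{LOP20,LS22}. Our treatment of multiplicity loci is modeled on the product theorem of Faltings \cite{Fal91} and on the differentiation method of \cite{EKL95}. Estimates along the diagonal for polarizations of volume one also appear in \cite{Xu26}, and in \cite{HLS26}, which builds on work of OpenAI. In particular, \cite{Xu26} uses a lower bound for Seshadri constants outside codimension two, which is close in spirit to Theorem \ref{thm:nef}.

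\head{Structure of the paper.}
Background is collected in \S\ref{sec:prelim}. In \S\ref{sec:large} we study polarizations for which $m$ is large. Theorems \ref{thm:main} and \ref{thm:depth} are proved in \S\ref{sec:depth}, and the two corollaries in \S\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and conventions}
\begin{enumerate}
\item For a Calabi--Yau threefold $X$, the group $\Pic(X)=H^2(X,\bZ)$ is a lattice in $N^1(X)_{\bR}$. Its elements are called \textit{integral classes}.
\item $\bP(\cE)$ parametrizes the rank one quotients of $\cE$, and $\xi$ is the class of $\cO(1)$. If $\cE$ has rank three and $c_1(\cE)=0$, then $\xi^2,\xi^3,\xi^4,\xi^5$ push forward to $1,\,0,\,-c_2(\cE),\,c_3(\cE)$ respectively.
\item On a smooth projective curve, $\mu_{\max}$ and $\mu_{\min}$ are the extreme Harder--Narasimhan slopes of a vector bundle. They are multiplied by $a$ under $\Sym^a$, and by the degree under a finite pullback. The number $\mu_{\min}(\cE)$ is the infimum of $\deg Q/\deg g$ over all finite covers $g$ and all quotient line bundles $Q$ of $g^*\cE$. In particular, $\cE$ is nef if and only if $\mu_{\min}(\cE)\geq0$. See \cite[Chapter 6]{Laz04}.
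\end{enumerate}

\subsection{Minimal models}

Let $X$ be a Calabi--Yau threefold. A \textit{marked minimal model} of $X$ is a birational map $X\dashrightarrow Y$ to a projective $\bQ$-factorial terminal threefold with $K_Y$ nef, taken up to isomorphisms of $Y$ compatible with the map. Every such map is a composition of flops, and $Y$ is again a Calabi--Yau threefold with the same Betti numbers \cite{Kol89}. The marking identifies the Picard groups, the pseudo-effective cones and the volume functions of $X$ and $Y$. A big $\bR$-class whose divisorial Zariski decomposition has no negative part is nef on some marked minimal model \cite{BCHM}.

\begin{lem}\label{lem:depth}
If $\rho(X)\geq2$ and $X$ has at most $N$ marked minimal models, then $\depth(X)\leq N-1$.
\end{lem}

\begin{proof}
It suffices to find a peripheral model in each connected component of the adjacency graph. Suppose that some component has none. Let $U$ be the union of its nef cones, with the origin removed. It is closed in $N^1(X)_{\bR}\setminus\{0\}$.

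Let $B\in U$ be nef on the model $Y$ of this component. Then $B$ is big and $B^2\cdot E>0$ for every prime divisor $E$. By \cite{Bir17}, the augmented base locus of $B$ contains no divisor. The same then holds for all classes near $B$, so each of them is nef on some marked minimal model. There are finitely many nef cones, and they are closed. Hence a small neighborhood of $B$ meets only those containing $B$, and these belong to models adjacent to $Y$. So $U$ is also open.

Since $\rho(X)\geq2$, the space $N^1(X)_{\bR}\setminus\{0\}$ is connected. It is therefore equal to $U$, which is absurd.
\end{proof}

\subsection{Volumes and minimal degrees}

We use the following facts from \cite[Theorem A and Corollary C]{BFJ09} on a smooth projective threefold $Y$. The volume is of class $C^1$ on the big cone. At a nef and big class $L$, its derivative in the direction $M$ is $3L^2\cdot M$. At any big class $D$, its derivative in the direction of a prime divisor $E$ is three times the restricted volume of $D$ on $E$, and so is at most $3\vol(D|_E)$.

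\begin{definition}
Let $L$ be a nef and big $\bR$-class on a Calabi--Yau threefold $Y$. Its \textit{minimal degree} is
\[
m(L):=\inf_M\frac{M\cdot L^2}{(L^3)^{2/3}},
\]
where $M$ runs over the non-zero pseudo-effective integral classes.
\end{definition}

This number is unchanged by scaling $L$. If $L$ is nef on several marked minimal models, it is the same on all of them, because $3M\cdot L^2$ is a derivative of the volume.

\begin{lem}\label{lem:cont}
The function $m$ is upper semi-continuous on the set of nef and big classes of $Y$. If $L$ is nef and big and $D$ is nef, then
\[
m(L+D)\geq m(L)\cdot\bigl(L^3/(L+D)^3\bigr)^{2/3}.
\]
\end{lem}

\begin{proof}
The function $m$ is an infimum of continuous functions, and $M\cdot(L+D)^2\geq M\cdot L^2$ for pseudo-effective $M$.
\end{proof}

\subsection{Symmetric differentials}

Let $Y$ be a Calabi--Yau threefold. By \cite[Theorem 1.3]{CP19}, every torsion-free quotient of a tensor power of $\Omega_Y$ has pseudo-effective determinant. In particular, $\Omega_Y$ is semistable for every polarization.

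\begin{lem}\label{lem:tensor}
Let $\cE$ be $\Omega_Y$ or $T_Y$, let $b\geq1$, and let $M\in\Pic(Y)$. If $\Sym^b\cE\otimes\cO_Y(M)$ has a non-zero section, then $M$ is pseudo-effective and $M\neq0$.
\end{lem}

\begin{proof}
A Ricci-flat K\"ahler metric on $Y$ has holonomy $SU(3)$, and holomorphic tensors are parallel. So $H^0(Y,\Sym^b\cE)=0$, and $M\neq0$. Since $T_Y\simeq\wedge^2\Omega_Y$, the dual of $\Sym^b\cE$ is a direct summand of a tensor power of $\Omega_Y$. The section maps this dual onto a non-zero subsheaf of $\cO_Y(M)$. That subsheaf has pseudo-effective determinant, so $M$ is pseudo-effective.
\end{proof}

\subsection{A B\'ezout inequality}

The next lemma is standard; compare \cite[\S2]{Fal91}.

\begin{lem}\label{lem:bezout}
Let $V$ be a smooth projective threefold, let $D$ and $\xi$ be nef divisors, and let $\fb\neq0$ be an ideal sheaf such that $\fb\otimes\cO_V(D)$ is globally generated. Let $W$ be a sum of distinct irreducible components of the zero locus of $\fb$, all of codimension $r$. If all local sections of $\fb$ have multiplicity at least $w$ along $W$, then
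\[
w^r\,W\cdot\xi^{3-r}\leq D^r\cdot\xi^{3-r}.
\]
\end{lem}

\begin{proof}
Cut $V$ successively by $r$ general members of $|\fb\otimes\cO_V(D)|$. Before each cut, discard the components of the current cycle that lie in the zero locus of $\fb$. Every intersection is then proper, and discarding components does not increase intersection numbers with nef classes. A discarded component has codimension less than $r$, so it contains no component of $W$. Hence each component of $W$ occurs in the final cycle with multiplicity at least $w^r$.
\end{proof}

\subsection{Bounded families}

A set of projective varieties is \textit{bounded} (resp. \textit{bounded in codimension one}) if each member is isomorphic (resp. isomorphic in codimension one) to a closed fiber of one fixed projective morphism between schemes of finite type.

\begin{lem}\label{lem:birkar}
For every $v>0$ there is a bounded family with the following property. If a Calabi--Yau threefold $X$ has a big divisor $H$ with $\vol(H)\leq v$, then some minimal model of $X$ belongs to the family.
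\end{lem}

\begin{proof}
Let $X'$ be the ample model of $H$, which exists by \cite{BCHM}. It has canonical singularities and $K_{X'}\sim0$. The pushforward of $H$ is an ample $\bQ$-Cartier Weil divisor of volume at most $v$. So $X'$ is bounded by \cite[Corollary 1.6]{Bir23}. A $\bQ$-factorial terminalization $Y\to X'$ is a $(3,r,1)$-Fano type fibration, with $r$ depending only on $v$. Hence $Y$ is bounded by \cite[Theorem 1.3]{Bir24}, and it is a minimal model of $X$.
\end{proof}

\section{Polarizations of large minimal degree}\label{sec:large}

The goal of this section is the following theorem.

\begin{thm}\label{thm:pinch}
Let $Y$ be a Calabi--Yau threefold, and let $L$ be a nef $\bR$-class with $L^3=1$ and $m(L)>10^6$. Then
\begin{enumerate}
\item $c_2(Y)\cdot L\leq600$,
\item $c_2(Y)\cdot L\geq|e(Y)|/100$, and
\item $13(M\cdot L^2)L-M$ is pseudo-effective for every pseudo-effective $\bR$-class $M$.
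\end{enumerate}
\end{thm}

There are arbitrarily small ample classes $D$ such that $L+D$ is rational. Lemma \ref{lem:cont} gives $m(L+D)>10^6$ for small $D$, and the three conclusions pass to limits. So for the rest of this section we assume that
\[
A=kL\ \text{ is a very ample divisor},\qquad k=(A^3)^{1/3}.
\]
We write $\cV(i)=\cV\otimes\cO_Y(iA)$. Let $S\in|A|$ be general, and let $C\subset S$ be the intersection with a second general member. After replacing $A$ by a multiple, $\Omega_Y|_C$ is semistable of degree zero \cite{MR82}.

\subsection{Existence of a symmetric differential}

\begin{lem}\label{lem:h0}
Let $\cE$ be $\Omega_Y$ or $T_Y$, and let $\cV=\Sym^j\cE$. For $i<0$, the sheaf $\cV(i)$ has no non-zero section on $S$ or on $Y$. For $i\geq0$,
\[
h^0(S,\cV(i))\leq k^3\binom{j+2}{2}\binom{i+2}{2},\qquad
h^0(Y,\cV(i))\leq k^3\binom{j+2}{2}\binom{i+3}{3}.
\]
\end{lem}

\begin{proof}
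The bundle $\cV(i)|_C$ is semistable of slope $ik^3$ and rank $\binom{j+2}2$. It has no sections for $i<0$. For $i\geq0$, its space of sections has dimension at most $\binom{j+2}{2}(ik^3+1)\leq k^3\binom{j+2}{2}(i+1)$. Now sum over the restriction sequences, first for $C\subset S$ and then for $S\subset Y$.
\end{proof}

\begin{lem}\label{lem:sigma}
There are positive integers $i,j$ with $ik\leq5j$ and $H^0(Y,(\Sym^j\Omega_Y)(i))\neq0$.
\end{lem}

\begin{proof}
Filter $H^0(Y\times Y,\cO(nA)\boxtimes\cO(nA))$ by the order of vanishing along the diagonal. The $a$-th graded piece embeds in $H^0(Y,(\Sym^a\Omega_Y)(2n))$. Let $j$ be the largest index of a non-zero piece. By Lemma \ref{lem:h0},
\[
h^0(Y,\cO(nA))^2\leq k^3\binom{j+3}{3}\binom{2n+3}{3}.
\]
The left side is asymptotic to $k^6n^6/36$ as $n\to\infty$. Hence $j\geq(\frac12-o(1))kn$, and we take $i=2n$ with $n$ large.
\end{proof}

\subsection{Positivity of the cotangent bundle}

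\begin{thm}\label{thm:nef}
There is a closed subset $\Sigma\subset Y$ of dimension at most one with the following property. For every non-constant morphism $\nu\colon\Gamma\to Y$ from a smooth projective curve with $\nu(\Gamma)\not\subset\Sigma$,
\[
\mu_{\min}(\nu^*\Omega_Y)\geq-10\deg\nu^*L,\qquad\mu_{\max}(\nu^*\Omega_Y)\leq20\deg\nu^*L.
\]
\end{thm}

\begin{proof}
Let $\pi\colon P=\bP(\Omega_Y)\to Y$ be the projection. Lemma \ref{lem:sigma} gives a non-zero section $\sigma$ of $\cL=\cO_P(j\xi+i\pi^*A)$ with $ik\leq5j$. Replacing $\sigma$ by a power, we may assume that $j=24q$ with $q\in\bN$. For $1\leq a\leq4$, put
\[
Z_a=\{p\in P\mid\mult_p\sigma\geq aq\},
\]
and let $\Sigma=\pi(Z_4)$. In Steps 1--3 we assume that $\dim\Sigma\geq2$ and derive a contradiction.

\step{1} We find a subvariety along which the multiplicity of $\sigma$ jumps.

Let $W_4$ be a component of $Z_4$ with $\dim\pi(W_4)\geq2$. Choose components $W_a$ of $Z_a$ with $W_4\subset W_3\subset W_2\subset W_1$. Their dimensions lie in $\{2,3,4\}$, so $W_a=W_{a+1}$ for some $a\leq3$. Call this variety $W$, and let $r\in\{1,2,3\}$ be its codimension in $P$.

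Let $\fa\subset\cO_P$ be the ideal generated by the derivatives of $\sigma$ of order less than $aq$. Its zero locus is $Z_a$, of which $W$ is a component. Since $W\subset Z_{a+1}$, all local sections of $\fa$ have multiplicity at least $q$ at every point of $W$.

\step{2} We bound the degree of the integral class $M:=\pi_*(\xi^{3-r}\cdot W)\in\Pic(Y)$.

Let $\cD$ be the bundle of differential operators $\cL\to\cL$ of order less than $aq$. Applying operators to $\sigma$ gives a surjection $\cD\to\fa\otimes\cL$. The bundle $\cD$ has a filtration whose graded pieces are symmetric powers of $T_P$.

Take $C$ general with respect to $\sigma$, and put $P_C=\pi^{-1}(C)$. The bundles $\Omega_Y|_C$ and $T_Y|_C$ are semistable of degree zero, hence nef. In particular $\xi$ is nef on $P_C$. Now $T_P$ is an extension of $\pi^*T_Y$ by $T_{P/Y}$, and $T_{P/Y}$ is a quotient of $\pi^*T_Y\otimes\cO(\xi)$. So $T_P|_{P_C}$ is nef, and so is $\cD|_{P_C}$.

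Let $\theta$ be an ample $\bQ$-divisor on $P_C$. For $n$ large and divisible, $\Sym^n(\cD|_{P_C})\otimes\cO(n\theta)$ is globally generated. The same is true of its quotient
\[
(\fa\cO_{P_C})^n\otimes\cO_{P_C}\bigl(n(j\xi+i\pi^*A+\theta)\bigr).
\]
By Bertini's theorem, $W_C=W\cap P_C$ is generically reduced of pure codimension $r$ in $P_C$, and its components are components of $Z_a\cap P_C$. Apply Lemma \ref{lem:bezout} with $w=nq$, and let $\theta$ tend to zero. Since $\xi^3=0$ on $P_C$, we obtain
\[
q^r\,W_C\cdot\xi^{3-r}\leq(j\xi+i\pi^*A)^r\cdot\xi^{3-r}\cdot P_C=r\,j^{r-1}\,i\,k^3.
\]
By the projection formula, $W_C\cdot\xi^{3-r}=M\cdot C=k^2\,M\cdot L^2$. Therefore
\begin{equation}\label{eq:M}
M\cdot L^2\leq r\cdot24^r\cdot\frac{ik}{j}\leq15\cdot24^3<10^6.
\end{equation}

\step{3} We show that $M$ is pseudo-effective and non-zero.

If $\pi(W)$ is a surface $E$, the general fiber of $W\to E$ has dimension $3-r$. Then $M$ is a positive multiple of $E$.

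If $\pi(W)=Y$ and $r=1$, then $W\sim b\xi+\pi^*M'$ with $b\geq1$. Since $\pi_*\xi^3=0$, we have $M'=M$. So $W$ defines a non-zero section of $\Sym^b\Omega_Y\otimes\cO(M)$.

In the remaining case $\pi(W)=Y$ and $r=2$, so $W\to Y$ is generically finite of some degree $b$. The tautological quotient is a nowhere vanishing section of $\pi^*T_Y\otimes\cO(\xi)$ on $W$. Over the complement of a set of codimension two in $Y$, the normalization of $W$ is finite and flat. There the norm of this section, that is, the product of its $b$ branches, is a non-zero section of $\Sym^bT_Y\otimes\cO(M)$. It extends to $Y$.

In the last two cases Lemma \ref{lem:tensor} applies. So in every case \eqref{eq:M} contradicts $m(L)>10^6$, and we conclude that $\dim\Sigma\leq1$.

\step{4} We prove the slope bounds.

Let $s\geq0$ be the least number such that $\mu_{\min}(\nu^*\Omega_Y)\geq-s\deg\nu^*L$ for all $\nu$ as in the statement. It is finite, because some twist of $\Omega_Y$ is globally generated. Fix such a $\nu$ and put $\ell=\deg\nu^*L$. As $\nu^*\Omega_Y$ has rank three and degree zero, $\mu_{\max}(\nu^*\Omega_Y)\leq2s\ell$. It remains to show that $s\leq10$.

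Let $Q$ be a quotient line bundle of $\nu^*\Omega_Y$, and let $g\colon\Gamma\to P$ be the corresponding lift of $\nu$. We have $\deg Q\geq-s\ell$. The bundle $g^*\Omega_P$ is an extension of $g^*\Omega_{P/Y}\subset\nu^*\Omega_Y\otimes Q^{-1}$ by $\nu^*\Omega_Y$. Hence
\[
\mu_{\max}(g^*\Omega_P)\leq3s\ell.
\]
Let $w$ be the multiplicity of $\sigma$ at a general point of $g(\Gamma)$. Since $\nu(\Gamma)\not\subset\Sigma$, we have $w<4q=j/6$. The $w$-jet of $\sigma$ pulls back to a non-zero section of $\Sym^w(g^*\Omega_P)\otimes g^*\cL$. It follows that
\[
0\leq3ws\ell+j\deg Q+ik\ell\leq j\left(\tfrac12s\ell+\deg Q+5\ell\right).
\]
This holds for all $\nu$ and $Q$, including those on finite covers of $\Gamma$. Therefore $s\leq\frac12s+5$, that is, $s\leq10$.
\end{proof}

\subsection{Chern classes and effective divisors}

\begin{proof}[Proof of Theorem \ref{thm:pinch}]
Choose $S$ so that $S\cap\Sigma$ is finite. By Theorem \ref{thm:nef}, the class $\xi+10L$ is nef on $\bP(\Omega_Y|_S)$, and $\xi+20L$ is nef on $\bP(T_Y|_S)$. Here we omit pullbacks from the notation.

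\step{1} On $\bP(\Omega_Y|_S)$ we have
\[
0\leq(\xi+10L)^4=-c_2(Y)\cdot A+600\,L^2\cdot A=k\,(600-c_2(Y)\cdot L).
\]
This proves (1).

\step{2} Let $\cE\in\{\Omega_Y,T_Y\}$ satisfy $c_3(\cE)=|e(Y)|$, and put $\cV=\Sym^j\cE$. We let $j\to\infty$. The constants in the error terms may depend on $Y$ and $A$.

We have $h^0(Y,\cV)=0$ by Lemma \ref{lem:tensor}. So Riemann--Roch on $\bP(\cE)$ gives
\[
h^2(Y,\cV)\geq\chi(Y,\cV)=\frac{|e(Y)|}{120}\,j^5+O(j^4).
\]
On the other hand, the exact sequences
\[
H^1(S,\cV(i))\to H^2(Y,\cV(i-1))\to H^2(Y,\cV(i))
\]
and Serre vanishing give $h^2(Y,\cV)\leq\sum_{i\geq1}h^1(S,\cV(i))$.

The canonical class of $\bP(\cE|_S)$ is $-3\xi+A$. The class $(j+3)\xi+(i-1)A$ is ample once $(i-1)k>20(j+3)$. For such $i$, Kodaira vanishing gives $h^1(S,\cV(i))=0$. This leaves $20j/k+O(1)$ values of $i$. Uniformly for these, Riemann--Roch, Lemma \ref{lem:h0} and Serre duality give
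\begin{align*}
\chi(S,\cV(i))&=\tfrac14k^3i^2j^2-\tfrac1{24}(c_2(Y)\cdot A)\,j^4+O(j^3),\\
h^0(S,\cV(i))&\leq\tfrac14k^3i^2j^2+O(j^3),\\
h^2(S,\cV(i))&=h^0(S,\cV^\vee(1-i))=O(j^2).
\end{align*}
Thus $h^1(S,\cV(i))\leq\frac{k}{24}(c_2(Y)\cdot L)\,j^4+O(j^3)$. Summing over $i$ and comparing coefficients of $j^5$, we find
\[
\frac{|e(Y)|}{120}\leq\frac{20}{24}\,c_2(Y)\cdot L.
\]
This proves (2).

\step{3} By linearity and continuity, it suffices to prove (3) for a prime divisor $E$. Put $\delta=E\cdot L^2$, so that $\delta>10^6$.

Let $\nu\colon\Gamma\to Y$ be the normalization of the intersection of $E$ with a general member of $|A|$. The conormal map $\nu^*\cO(-E)\to\nu^*\Omega_Y$ is non-zero, and $\nu(\Gamma)\not\subset\Sigma$. Theorem \ref{thm:nef} therefore gives $-E^2\cdot L\leq20\delta$. For $0\leq u\leq1/20$ this implies $(L-uE)\cdot L\cdot E\leq2\delta$. By the Hodge index theorem on a resolution of $E$, applied to the positive part of the Zariski decomposition,
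\[
\vol\bigl((L-uE)|_E\bigr)\leq\frac{(2\delta)^2}{\delta}=4\delta.
\]
So $\frac{d}{du}\vol(L-uE)\geq-12\delta$ as long as $u\leq1/20$ and $L-uE$ is big. Since $\vol(L)=1$ and $1/(13\delta)<1/20$, the class $L-uE$ remains big up to $u=1/(13\delta)$. Hence $13\delta L-E$ is big.
\end{proof}

\section{Calabi--Yau threefolds of bounded depth}\label{sec:depth}

In this section we set $K=10^6$ and $R=10^{15}$.

\subsection{Crossing one nef cone}

\begin{prop}\label{prop:chamber}
Let $Y$ be a Calabi--Yau threefold with $e(Y)\neq0$, and let $L$ be a nef and big $\bR$-class with $m(L)>RK$. Then every non-zero nef $\bR$-class $B$ on $Y$ is big, and $m(B)\geq m(L)/R$.
\end{prop}

\begin{proof}
Scale $L$ so that $L^3=1$. Put $L_u=(1-u)L+uB$, which is nef and big for $0\leq u<1$. Let $u_0$ be the supremum of those $u\in[0,1)$ such that $m(L_v)>K$ for all $v\in[0,u]$. By Lemma \ref{lem:cont}, $u_0>0$.

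\step{1} We estimate $L_u$ for $u<u_0$.

Let $L'$ be the positive multiple of $L_u$ with $L'^3=1$. The class $L+L'$ is a positive multiple of $L_v$ for some $v\in[0,u]$. So Theorem \ref{thm:pinch} applies to $L$, to $L'$ and, after scaling, to $L+L'$. The Euler number $e(Y)=2(h^{1,1}-h^{2,1})$ is even, so $|e(Y)|\geq2$. Parts (1) and (2) of the theorem give
\[
\bigl((L+L')^3\bigr)^{1/3}\leq50\,c_2(Y)\cdot(L+L')\leq60000.
\]
As $3L'\cdot L^2\leq(L+L')^3$, we get
\begin{equation}\label{eq:close}
13\,L'\cdot L^2\leq\tfrac{13}{3}\cdot60000^3<R.
\end{equation}
Let $M$ be pseudo-effective. By part (3), so is $13(M\cdot L'^2)L'-M$. Intersecting with $L^2$ and using \eqref{eq:close}, we find $M\cdot L^2\leq R\,M\cdot L'^2$. Together with \eqref{eq:close}, this shows that
\begin{equation}\label{eq:two}
m(L_u)\geq\frac{m(L)}{R},\qquad(L_u^3)^{1/3}\geq\frac{L_u\cdot L^2}{R}.
\end{equation}

\step{2} We let $u$ tend to $u_0$.

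The class $L_{u_0}$ is nef and non-zero, and $L$ is nef and big. Hence $L_{u_0}\cdot L^2>0$, and the second inequality in \eqref{eq:two} shows that $L_{u_0}$ is big. The first inequality and upper semi-continuity give $m(L_{u_0})\geq m(L)/R>K$.

Suppose that $u_0<1$. For $u$ slightly larger than $u_0$, the class $L_u$ is proportional to $L_{u_0}+tB$ with $t>0$ small. Then $m(L_u)>K$ by Lemma \ref{lem:cont}, contrary to the choice of $u_0$. Therefore $u_0=1$ and $L_{u_0}=B$.
\end{proof}

\begin{thm}\label{thm:m}
Let $X$ be a Calabi--Yau threefold with $e(X)\neq0$ and $\depth(X)\leq N$. Then $m(L)\leq10^{15N+21}$ for every nef and big $\bR$-class $L$ on every marked minimal model of $X$.
\end{thm}

\begin{proof}
Suppose that $L_0$ is nef and big on $Y_0$ and that $m(L_0)>R^{N+1}K$. Choose a chain $Y_0,\dots,Y_n$ of adjacent models with $n\leq N$ and $Y_n$ peripheral. For $1\leq a\leq n$, pick a non-zero class $L_a\in\Nef(Y_{a-1})\cap\Nef(Y_a)$. Let $L_{n+1}$ be a nef class showing that $Y_n$ is peripheral.

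All these models have Euler number $e(X)$. Applying Proposition \ref{prop:chamber} on $Y_0,\dots,Y_n$ in turn, we see that each $L_a$ is big and that $m(L_a)>R^{N+1-a}K$. In particular $L_{n+1}^3>0$, and $L_{n+1}^2\cdot E>0$ for every prime divisor $E$. This contradicts the choice of $L_{n+1}$.
\end{proof}

\subsection{Construction of the polarization}

We now pass from pseudo-effective classes of small degree to a big class of small volume. The group $G$ is included for use in \S\ref{sec:appl}.

\begin{prop}\label{prop:convex}
Let $X$ be a Calabi--Yau threefold of Picard number $\rho$. Assume that $m(L)\leq m_0$ for every nef and big $\bR$-class $L$ on every marked minimal model of $X$. Let $G$ be a finite group of automorphisms of $\Pic(X)$ preserving the pseudo-effective cone. Then there is a $G$-invariant big integral class $H$ with
\[
\vol(H)\leq(|G|\,\rho\,m_0)^3.
\]
\end{prop}

\begin{proof}
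Invariant big integral classes exist, since we can sum over an orbit. Among them, let $H$ have the smallest degree with respect to a fixed ample divisor.

\step{1} We construct a linear form that is not small on any non-zero pseudo-effective integral class.

Let $\Pi$ be the set of linear forms $\gamma$ on $N^1(X)_{\bR}$ that are non-negative on the pseudo-effective cone and satisfy $\gamma(H)=1$. It is a $G$-invariant compact convex set of dimension $\rho-1$. Its centroid $\gamma_0$ is $G$-invariant. A non-negative affine function on a convex body of dimension $\rho-1$ takes at the centroid at least $1/\rho$ of its maximum. Hence
\begin{equation}\label{eq:centroid}
\gamma_0(M)\geq\frac1\rho\max_{\gamma\in\Pi}\gamma(M)
\end{equation}
for every pseudo-effective class $M$. In particular $\gamma_0(M)>0$ if $M\neq0$.

Let $M$ be a non-zero pseudo-effective integral class, and put $M'=\sum_{g\in G}gM$. The class $H-M'$ is invariant and integral, and has smaller degree than $H$. So it is not big, and $\gamma(M')\geq\gamma(H)=1$ for some $\gamma\in\Pi$. By \eqref{eq:centroid},
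\begin{equation}\label{eq:gamma}
\gamma_0(M)=\frac{\gamma_0(M')}{|G|}\geq\frac1{|G|\rho}.
\end{equation}

\step{2} We realize $\gamma_0$ by the square of a nef class.

The pseudo-effective classes on which $\gamma_0$ equals $1$ form a compact set containing $H$. Let $L$ maximize the volume on this set, so that $\vol(L)\geq\vol(H)$. The divisorial Zariski decomposition of $L$ has no negative part. Otherwise its positive part would have the same volume and a smaller value of $\gamma_0$, and rescaling would contradict maximality. So $L$ is nef and big on some marked minimal model $Y$.

By maximality, the differential of the volume at $L$ is proportional to $\gamma_0$. Evaluating both at $L$, we find that $M\cdot L^2=\vol(L)\,\gamma_0(M)$ on $Y$ for every class $M$. Now \eqref{eq:gamma} gives
\[
m_0\geq m(L)\geq\frac{\vol(L)^{1/3}}{|G|\rho}\geq\frac{\vol(H)^{1/3}}{|G|\rho}.\qedhere
\]
\end{proof}

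\begin{proof}[Proof of Theorem \ref{thm:depth}]
The volume bound follows from Theorem \ref{thm:m} and Proposition \ref{prop:convex} with $G$ trivial. By \cite{Xu26}, the Picard numbers of Calabi--Yau threefolds are bounded by an absolute constant. So $\vol(H)$ is bounded in terms of $N$, and Lemma \ref{lem:birkar} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:depth} and Theorem \ref{thm:depth}, some minimal model $Y$ of $X$ lies in a bounded family. The threefolds $X$ and $Y$ are isomorphic in codimension one, and they are isomorphic if $N=1$.
\end{proof}

\section{Flops and Calabi--Yau fibrations}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{cor:flop}]
Minimal models are connected by flops. So if $X$ admits no flop, it has exactly one marked minimal model. By Theorem \ref{thm:main}, such $X$ form a bounded set. After stratifying the base of a bounding family, they are fibers of finitely many smooth projective morphisms with connected bases. Finally, the curves contracted by a flopping contraction are rational.
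\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fib}]
By Theorem \ref{thm:depth} we may assume that $\dim Z>0$. After a small $\bQ$-factorialization, which does not change the smooth generic fiber $X_\eta$, we may also assume that $X$ is $\bQ$-factorial.

\step{1} We find an effective big divisor of bounded volume on $X_\eta$.

The geometric generic fiber $X_{\overline\eta}$ is isomorphic, as a scheme, to a very general fiber $F$. The absolute Galois group of $\bC(Z)$ acts on $\Pic(X_{\overline\eta})$ through a finite group $G$ preserving the pseudo-effective cone. The rank of this lattice is bounded by \cite{Xu26}, so $|G|$ is bounded by Minkowski's theorem on finite subgroups of $GL_n(\bZ)$. Theorem \ref{thm:m} and Proposition \ref{prop:convex} give a Galois-invariant big class $H$ whose volume is bounded in terms of $N$.

By \cite[Corollary 1.4]{Bir23}, there is an absolute constant $b$ such that $|bH|$ defines a birational map. Its image is a non-degenerate threefold of degree at most $b^3\vol(H)$. Hence $h:=h^0(X_{\overline\eta},bH)\leq b^3\vol(H)+3$. The linear system $|bH|$ descends to a Severi--Brauer variety of dimension $h-1$ over $\bC(Z)$, which has a closed point of some degree $h'\leq h$. The sum of the corresponding conjugate divisors is an effective divisor on $X_\eta$ of class $h'bH$. Let $A$ be its closure in $X$. Then $A$ is big over $Z$, and its volume on a general fiber is at most some $v\in\bN$ depending only on $N$.

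\step{2} We apply the polarized theorem.

For small $t>0$ the pair $(X,tA)$ is klt. By \cite{BCHM} it has a log canonical model $f'\colon X'\to Z$. The map $X\dashrightarrow X'$ extracts no divisor. It is crepant for $K_X$, because $K_X\sim_{\bQ,Z}0$. So $X'$ is $\epsilon$-lc, $K_{X'}\sim_{\bQ,Z}0$, and $f'^*H_Z-K_{X'}$ is pseudo-effective.

The pushforward $A'$ of $A$ is a $\bQ$-Cartier Weil divisor, ample over $Z$, with volume at most $v$ on a general fiber. Thus $((X',0),A')\to(Z,H_Z)$ is a weak $(d,\{0\},v,r,\epsilon)$-polarized log Calabi--Yau fibration in the sense of \cite{JJZ}. Its general fiber has rational singularities and is birational to a general fiber of $f$, so it has irregularity zero. By \cite[Theorem 1.7]{JJZ}, the pair $(X',f'^*H_Z)$ is log bounded. Since $X\dashrightarrow X'$ extracts no divisor, \cite[Lemma 4.3 and Remark 4.4]{JJZ} show that $X$ is bounded in codimension one.
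\end{proof}

\end{document}
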